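\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb,dsfont}

\def\R{\mathds{R}}
\def\cL{\mathcal{L}}
\def\cG{\mathcal{G}}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}
\def\l{\lambda}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\e{\varepsilon}
\def\vk{\varkappa}
\def\iu{\mathrm{i}}
\def\one{\mathds{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\allowdisplaybreaks

\title{Phase-space bounds for the discrete spectrum of convolution operators with potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\begin{quote}
\noindent{\bf Abstract.} We estimate the number of eigenvalues of the sum of a convolution operator and a potential in $L_2(\R^d)$ by an integral over a neighbourhood of the classically allowed region of the phase space. The estimate contains the upper bound of Borisov, Piatnitski and Zhizhina as a limiting case and stays finite in many situations where that bound is infinite. It rests on a new trace inequality with the sharp semiclassical constant, a multiplicative counterpart of a recent inequality of Kumar and Meka. We also find which moments of the eigenvalues are always controlled by their classical values, and we obtain the asymptotics of the eigenvalues accumulating at the essential spectrum. For Schr\"odinger operators the same estimate lowers the best known constant in the Cwikel--Lieb--Rozenblum inequality in every dimension $d\ge3$; for $d=3$, Lieb's value $6.869$ is replaced by $6.366$.

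\medskip

\noindent{\bf Keywords:} convolution operator, potential, discrete spectrum, trace inequality, Cwikel--Lieb--Rozenblum inequality.

\medskip

\noindent{\bf Mathematics Subject Classification:} 47G10, 35P15, 35P20, 47A63.
\end{quote}}

\section{Introduction}

The subject of this paper is the number of eigenvalues of the bounded self-adjoint operator
\begin{equation}\label{L}
(\cL u)(x)=\int\limits_{\R^d}a(x-y)u(y)\,dy+V(x)u(x)
\end{equation}
in $L_2(\R^d)$, where the kernel $a$ is integrable and the real continuous potential $V$ vanishes at infinity. We look for estimates valid for all such $a$ and $V$, with no smoothness assumptions.

Operators (\ref{L}) govern the density of a population in the continuous contact model \cite{KKP}. There $a$ describes the dispersal of offspring, $V$ is the local excess of births over deaths, and the eigenvalues above the essential spectrum give exponentially growing modes. For the spectral theory in this setting see \cite{KMPZ,KMV,MV}.

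Borisov, Piatnitski and Zhizhina \cite{BPZ1} found the essential spectrum of $\cL$ and gave conditions for the existence of finitely or infinitely many eigenvalues. They also proved that the number of eigenvalues below the essential spectrum is at most a product $I_aI_V$ of two integrals, one depending on the kernel and the other on the potential. In \cite{BPZ2} they admitted rougher potentials and gave further conditions for an infinite discrete spectrum. The product $I_aI_V$ is the trace of a Birman--Schwinger operator. It collects contributions from the whole phase space, and it is infinite as soon as the negative part of $V$, or of the Fourier image of $a$, fails to be integrable.

For Schr\"odinger operators this defect of trace bounds is removed by the inequality of Cwikel, Lieb and Rozenblum \cite{Cw,Li,Ro}. It was extended to general kinetic energies in \cite{HHRV} and, with better constants, by Hundertmark, Kunstmann, Ried and Vugalter \cite{HKRV}. The method of \cite{HKRV} was optimized by Carvalho Corso and Ried \cite{CR}. To our knowledge, the best constants for the Laplacian so far are those of \cite{CR} for $d\ge5$ and those obtained by Lieb in 1976 for $d=3,4$.

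Our main result is a family of upper bounds for the number of eigenvalues of $\cL$, depending on a parameter $\vk>1$. As $\vk\to\infty$ it gives the bound $I_aI_V$, and as $\vk\to1$ the domain of integration shrinks to the classically allowed region. We show in what sense the bound is optimal, and we derive conditions for a finite discrete spectrum and the asymptotics of an infinite one. The bound is also new for Schr\"odinger operators, where it improves all the constants just mentioned.

The proofs are based on a trace inequality for the product of two non-negative operators. Kumar and Meka \cite{KM} recently proved an inequality of this kind for the sum of two Hermitian matrices; its analogue in free probability is due to Hein\"avaara \cite{He}. We take from \cite{KM} the idea of truncating both operators at a common moving level. What we add is the multiplicative form of the inequality, with its extremal function $t-t^{-1}-2\ln t$, and the spectral consequences. The multiplicative form is the one that fits the Birman--Schwinger principle and so reaches the edge of the essential spectrum.

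\section{Problem setup and main results}

Let $a\in L_1(\R^d)$ satisfy $a(-x)=\overline{a(x)}$, and let $V$ be real, continuous and vanishing at infinity. The function
\begin{equation*}
\hat a(\xi):=\int\limits_{\R^d}a(x)e^{-\iu x\cdot\xi}\,dx
\end{equation*}
is also real, continuous and vanishing at infinity. We write $g(D)$, $D=-\iu\nabla$, for the Fourier multiplier with a symbol $g$, so that $\cL=\hat a(D)+V$. The unitary Fourier transform of $u$ is denoted by $\tilde u$, the Lebesgue measure of a set by $|\cdot|$, and the volume of the unit ball by $\omega_d$. We let $t_\pm:=\max\{\pm t,0\}$. Double integrals are taken over $\R^d\times\R^d$.

As in \cite{BPZ1}, we denote
\begin{equation*}
a_{\min}:=\inf\hat a,\qquad V_{\min}:=\inf V,\qquad \mu_0:=\min\{a_{\min},V_{\min}\}.
\end{equation*}
The point $\mu_0$ is the bottom of the essential spectrum of $\cL$, see \cite[Thm.~2.1]{BPZ1}, \cite[Thm.~1]{BPZ2}. We suppose that $\mu_0<0$, since otherwise $\cL\ge0$. For $\l\le\mu_0$, let $N(\l)$ be the number of eigenvalues $\l_k<\l$ of $\cL$, counted with multiplicities, and let
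\begin{equation*}
f_\l(x):=\frac{V_-(x)}{|\l|-V_-(x)},\qquad g_\l(\xi):=\frac{\hat a_-(\xi)}{|\l|-\hat a_-(\xi)}.
\end{equation*}
For $\l=\mu_0$ these functions may take the value $+\infty$, and we agree that $0\cdot\infty=0$. It is easy to check that
\begin{equation}\label{allowed}
f_\l(x)g_\l(\xi)>1\quad\Longleftrightarrow\quad \hat a(\xi)+V(x)<\l.
\end{equation}
Finally, we introduce the non-decreasing function
\begin{equation*}
\Phi(t):=\begin{cases}0,&t\le1,\\ t-t^{-1}-2\ln t,&t>1,\end{cases}
\qquad\qquad \Phi'(t)=\Big(1-\frac1t\Big)_+^2\quad\text{for}\quad t>0.
\end{equation*}

Our main result is the following upper bound.

\begin{theorem}\label{thN}
For all $\l\le\mu_0$ and $\vk>1$,
\begin{equation}\label{main}
N(\l)\le\frac{1}{(2\pi)^d\,\Phi(\vk)}\iint\Phi\big(\vk f_\l(x)g_\l(\xi)\big)\,dx\,d\xi.
\end{equation}
\end{theorem}

It is a consequence of a sharp trace inequality.

\begin{theorem}\label{thTr}
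For all bounded measurable functions $f,g\ge0$ on $\R^d$,
\begin{equation}\label{trace}
\Tr\Phi\big(f^{\frac12}g(D)f^{\frac12}\big)\le\frac1{(2\pi)^d}\iint\Phi\big(f(x)g(\xi)\big)\,dx\,d\xi.
\end{equation}
The factor $(2\pi)^{-d}$ cannot be decreased.
\end{theorem}

For a fixed kernel, the right-hand side of (\ref{main}) is the integral of a function of $V_-(x)$. The next theorem shows that no estimate of this form can be essentially better.

\begin{theorem}\label{thOpt}
Let $\hat a\le0$ be radial, let $|\hat a|$ be non-increasing in $|\xi|$, and fix $\l\le a_{\min}$, $\l<0$. Assume that a non-decreasing function $\cG:[0,|\l|)\to[0,\infty]$ with $\cG(0)=0$ satisfies
\begin{equation*}
N(\l)\le\int\limits_{\R^d}\cG(V_-(x))\,dx\qquad\text{for all}\quad V\in C_0^\infty(\R^d),\quad \l<V\le0.
\end{equation*}
Then for all $\e>0$ and $v\in(0,|\l|)$ we have
\begin{equation}\label{opt}
\cG(v)\ge c\int\limits_{\{tg_\l>1+\e\}}tg_\l(\xi)\,d\xi,\qquad t:=\frac v{|\l|-v},
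\end{equation}
where $c>0$ depends only on $d$ and $\e$.
\end{theorem}

The classically allowed region alone does not control the number of eigenvalues, but it does control their higher moments. Below $t_+^0$ is the indicator of the set $t>0$.

\begin{theorem}\label{thM}
For all $\l\le\mu_0$ and $\g\ge2$,
\begin{equation}\label{moments}
\sum_k(\l-\l_k)_+^\g\le\frac{R_\g}{(2\pi)^d}\iint\big(\l-\hat a(\xi)-V(x)\big)_+^\g\,dx\,d\xi,
\end{equation}
where $R_\g=1$ for $\g\ge3$ and $R_\g=4$ for $2\le\g<3$. No constant $R_\g<1$ serves for all $a$ and $V$, and for $0\le\g<2$ no finite constant does.
\end{theorem}

The following two theorems concern the finiteness of the discrete spectrum.

\begin{theorem}\label{thF}
Let $V_{\min}<a_{\min}$. Assume that for some $q>1$ we have $\hat a_-\in L_q(\R^d)$ and $|\{V<V_{\min}+t\}|=O(t^q)$ as $t\to+0$. Then $N(\mu_0)<\infty$.
\end{theorem}

For $q>1$ and $\vk>1$ we denote
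\begin{equation*}
C_q(\vk):=\frac{2\vk^q}{q(q^2-1)\Phi(\vk)},\qquad C_q:=\inf_{\vk>1}C_q(\vk).
\end{equation*}

\begin{theorem}\label{thW}
Let $V_{\min}<a_{\min}$ and $\hat a(\xi)=-B(\xi)+o(|\xi|^{-\b})$ as $|\xi|\to\infty$, where $B$ is continuous outside the origin and homogeneous of degree $-\b$, $0<\b<d$. Assume that one of the following conditions holds.
\begin{enumerate}
\item The minimum of $V$ is attained at a single point $x_0$, and $V(x_0+x)-V_{\min}=W(x)+o(|x|^\a)$ as $x\to0$, where $W$ is continuous, positive outside the origin and homogeneous of degree $\a>\b$.
\item The set $\Omega:=\{V=V_{\min}\}$ has positive measure. In this case we let $\a=\infty$, $x_0=0$, $W=0$ on $\Omega$ and $W=+\infty$ outside $\Omega$.
\end{enumerate}
Then, with $q:=d/\b$,
\begin{equation}\label{weyl}
\lim_{\tau\to+0}\tau^{\frac d\b-\frac d\a}N(\mu_0-\tau)=Z:=\frac{|\{B>1\}|}{(2\pi)^d}\int\limits_{\R^d}\frac{dy}{(1+W(y))^q}.
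\end{equation}
The right-hand side of (\ref{main}) with $\l=\mu_0-\tau$, multiplied by the same power of $\tau$, tends to $C_q(\vk)Z$.
\end{theorem}

Our last result deals with Schr\"odinger type operators. Given measurable functions $T,U:\R^d\to[0,\infty)$, let $N(T,U)$ be the supremum of the dimensions of subspaces whose non-zero elements satisfy $\int T|\tilde u|^2\,d\xi<\int U|u|^2\,dx<\infty$. Under the usual assumptions this is the number of negative eigenvalues of $T(D)-U$.

\begin{theorem}\label{thCLR}
For each $\vk>1$, with the convention $0/0=0$,
\begin{equation}\label{genT}
N(T,U)\le\frac1{(2\pi)^d\,\Phi(\vk)}\iint\Phi\Big(\frac{\vk U(x)}{T(\xi)}\Big)\,dx\,d\xi.
\end{equation}
In particular, if $0<s<\frac d2$ and $q=\frac d{2s}$, the number of negative eigenvalues of $(-\Delta)^s-U$ does not exceed
\begin{equation}\label{clr}
C_q\,\frac{\omega_d}{(2\pi)^d}\int\limits_{\R^d}U^q\,dx,\qquad\text{and}\qquad C_q\le\frac{2e^3}9\,\frac{q^2}{q^2-1}.
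\end{equation}
\end{theorem}

\section{Discussion of main results}

We have stated the results for the lower edge of the spectrum; the upper edge is covered by passing to $-\cL$. The proofs use only that $\hat a$ and $V$ are real, continuous and vanish at infinity. Hence the Fourier transform allows one to interchange these two functions in each theorem.

Theorem~2.8 in \cite{BPZ1} states that, for $V_{\min}\le a_{\min}$,
\begin{equation}\label{old}
N(\mu_0)\le I_aI_V=\frac1{(2\pi)^d}\iint f_{\mu_0}(x)g_{\mu_0}(\xi)\,dx\,d\xi.
\end{equation}
Since $\Phi(t)\le t$ and $\Phi(\vk)/\vk\to1$, this follows from (\ref{main}) as $\vk\to\infty$. If $I_aI_V$ is finite and the set $\{f_{\mu_0}g_{\mu_0}>0\}$ has infinite measure, a finite $\vk$ gives a strictly smaller bound. Indeed, $\Phi(t)\le t-2(\ln t)_+$, so for every $\Lambda$ and all large $\vk$ the right-hand side of (\ref{main}) is at most $(\vk I_aI_V-\Lambda\ln\vk)/\Phi(\vk)$, while $\Phi(\vk)=\vk-O(\ln\vk)$.

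The main gain is that the integrand in (\ref{main}) vanishes unless $f_\l g_\l>1/\vk$. Suppose that $V_{\min}<a_{\min}<0$, that $V$ has a single minimum of order $\a<d$, and that $-\hat a(\xi)$ is of order $|\xi|^{-\b}$ at infinity. Bound (\ref{old}) is finite only if $\b>d$ and $V_-\in L_1(\R^d)$. By Theorem~\ref{thF}, $N(\mu_0)$ is finite for all $\b>\a$, however slowly $V$ decays. This range cannot be extended below $\b=\a$, since for $\b<\a$ there are infinitely many eigenvalues by \cite[Thm.~5]{BPZ2}.

Theorem~\ref{thW} adds the rate of accumulation to that result and, for flat wells, to \cite[Thm.~2.7]{BPZ1}, provided $\hat a$ has the stated asymptotics. Formulae of type (\ref{weyl}) are classical for related operators, see \cite{Wi} and \cite[Thm.~XIII.82]{RS}. Its role here is to show that, when $Z>0$, estimate (\ref{main}) has the exact order and overshoots only by the factor $C_q$.

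Estimate (\ref{main}) has the form considered in Theorem~\ref{thOpt}, with
\begin{equation*}
\cG(v)\le\frac{\vk}{(2\pi)^d\,\Phi(\vk)}\int\limits_{\{tg_\l>1/\vk\}}tg_\l(\xi)\,d\xi.
\end{equation*}
This differs from the lower bound (\ref{opt}) only by a constant factor and by the levels $1/\vk$ and $1+\e$, both of which can be taken arbitrarily close to $1$. By Theorem~\ref{thM} with $\g=0$, the volume of region (\ref{allowed}) itself gives no bound for $N(\l)$.

The part $\g\ge3$ of Theorem~\ref{thM} is the inequality of \cite{KM} transferred to the phase space, and the part $\g=2$ is an additive version of the splitting used in \cite{HKRV}. For the Laplacian, the semiclassical constant in such Lieb--Thirring inequalities \cite{LT} is known to be valid for $\g\ge\frac32$ \cite{LW}. In (\ref{moments}) both the symbol and the potential are arbitrary.

The closest predecessor of (\ref{genT}) is the bound in \cite[Sect.~3]{HKRV}. It has the same form, with $\Phi(t)$ replaced by $(t-1)_+^2/t$ under the integral and $\Phi(\vk)$ replaced by $(\sqrt\vk-1)^2$ in the denominator. We have $\Phi(t)\le(t-1)_+^2/t$ for all $t>0$, and $\Phi(\vk)>(\sqrt\vk-1)^2$ for $\vk\ge5$. Thus (\ref{genT}) is better for all $T$ and $U$ when $\vk\ge5$; for $\vk$ close to $1$ neither bound dominates the other. For the Laplacian, the constants multiplying the phase-space volume compare as follows. The first two rows are rounded from \cite[Table~1]{HKRV}, and the third is rounded upwards.

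\begin{center}
\begin{tabular}{l|cccc}
$d$&3&4&5&6\\ \hline
Lieb \cite{Li}&6.869&6.034&5.967&6.075\\
Hundertmark et al.\ \cite{HKRV}&7.552&6.328&5.954&5.771\\
$C_{d/2}(\vk)$&\bf6.366&\bf5.271&\bf4.928&\bf4.769\\
$\vk$&11&5&3.5&2.8
\end{tabular}
\end{center}

\noindent The optimization in \cite{CR} lowers the second row slightly for $d\ge4$, but its values exceed $5.34$ in every dimension. By (\ref{clr}), $C_{d/2}<5.03$ for all $d\ge6$, and $\limsup_{d\to\infty}C_{d/2}<4.47$.

These constants bear directly on the population model. Let $d=3$, $a(x)=e^{-|x|}/(4\pi|x|)$ and $0\le V<1$. Then $\hat a(\xi)=(1+|\xi|^2)^{-1}$, and for the operator $-\cL$ we have $\mu_0=-1$, $g_{\mu_0}=|\xi|^{-2}$ and $f_{\mu_0}=V/(1-V)$. For $V\not\equiv0$ bound (\ref{old}) is infinite, whereas by Theorem~\ref{thN} and (\ref{weak}) below the number of eigenvalues of $\cL$ above $1$ is at most
\begin{equation*}
0.1075\int\limits_{\R^3}\Big(\frac{V}{1-V}\Big)^{\frac32}dx.
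\end{equation*}

We do not claim that $C_q$ is the best constant in (\ref{clr}), or that $4$ is the best one in (\ref{moments}). Also, (\ref{main}) is infinite at $\l=\mu_0$ if one of the functions $f_{\mu_0}$, $g_{\mu_0}$ is not locally integrable and the other is non-trivial. Theorem~\ref{thOpt} shows that estimates of this form cannot avoid this.

\section{Trace inequality}

In this section we prove Theorem~\ref{thTr}. For a bounded self-adjoint operator $K$, we denote by $n(s;K)$ the dimension of its spectral subspace for $(s,\infty)$. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_2$.

\subsection{Inequality for matrices}

\begin{lemma}\label{lmMat}
Let $F=\sum_is_iP_i$ and $G=\sum_jt_jQ_j$ be the spectral decompositions of two non-negative Hermitian matrices, and let $w_{ij}:=\Tr P_iQ_j\ge0$. Then
\begin{equation}\label{mat}
\Tr\Phi\big(F^{\frac12}GF^{\frac12}\big)\le\sum_{i,j}w_{ij}\Phi(s_it_j).
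\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $F$ and $G$ are positive definite. Adapting the truncation of \cite[Sect.~2.1]{KM}, for $r>0$ we let
\begin{gather*}
F_r:=\sum_i\min\{s_i,r\}P_i,\qquad G_r:=\sum_j\max\{t_j,r^{-1}\}Q_j,\\
K_r:=F_r^{\frac12}G_rF_r^{\frac12},\qquad \ell(r):=\Tr\Phi(K_r).
\end{gather*}
For small $r$ the matrix $K_r$ is the identity and $\ell(r)=0$. For large $r$ the number $\ell(r)$ is the left-hand side of (\ref{mat}). The function $\ell$ is continuous, and it is continuously differentiable outside the finite set of points $s_i$, $t_j^{-1}$.

Take $r$ outside this set and denote $P:=\sum_{s_i>r}P_i$, $Q:=\sum_{t_j<1/r}Q_j$. Then
\begin{equation*}
r\frac{d}{dr}F_r^{\frac12}=\frac12PF_r^{\frac12},\qquad r\frac d{dr}G_r=-\frac1rQ,
\end{equation*}
and therefore
\begin{equation*}
r\frac d{dr}K_r=\frac12(PK_r+K_rP)-\frac1rF_r^{\frac12}QF_r^{\frac12}.
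\end{equation*}
We have $\ell'(r)=\Tr\big(\Phi'(K_r)\frac d{dr}K_r\big)$, and both $\Phi'(K_r)$ and $F_r^{1/2}QF_r^{1/2}$ are non-negative. Moreover, for all $t>0$,
\begin{equation*}
t\Phi'(t)=\frac{(t-1)_+^2}{t}\le\theta(t):=t-2+t^{-1}.
\end{equation*}
Hence
\begin{equation*}
r\ell'(r)\le\Tr\big(PK_r\Phi'(K_r)\big)\le\Tr\big(P\theta(K_r)\big).
\end{equation*}
The last trace can be computed exactly. Since $F_r^{\pm1/2}P=PF_r^{\pm1/2}=r^{\pm1/2}P$, we get
\begin{equation*}
\Tr PK_r=r\Tr PG_r,\qquad \Tr PK_r^{-1}=r^{-1}\Tr PG_r^{-1}.
\end{equation*}
Thus $\Tr P\theta(K_r)=\Tr P\theta(rG_r)$. As $\theta(\max\{t,1\})=t\Phi'(t)$, we arrive at
\begin{equation*}
\ell'(r)\le\sum_{i:\,s_i>r}\ \sum_jw_{ij}\,t_j\Phi'(rt_j).
\end{equation*}
Integrating over $r\in(0,\infty)$ and using $\int_0^{s_i}t_j\Phi'(rt_j)\,dr=\Phi(s_it_j)$, we obtain (\ref{mat}).
\end{proof}

The next lemma is not used later. It shows that the dilations of $\Phi$ generate all inequalities of this type; for $\phi(t)=t^p$, $p\ge1$, it gives the trace inequality of Lieb and Thirring \cite{LT}.

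\begin{lemma}
Let $\phi\in C^4(0,\infty)$ be real. Inequality (\ref{mat}) with $\phi$ in place of $\Phi$ holds for all positive definite $F$, $G$ if and only if $(t^2\phi'(t))'''\ge0$ for all $t>0$.
\end{lemma}

\begin{proof}
Let $K:=F^{1/2}GF^{1/2}$ and $\cD[\phi]:=\sum w_{ij}\phi(s_it_j)-\Tr\phi(K)$. The functional $\cD$ vanishes on $1$, $\ln t$, $t$ and $t^{-1}$. Let $[c_1,c_2]$ be the convex hull of the numbers $s_it_j$; it contains the spectrum of $K$. We expand $t^2\phi'(t)$ by the Taylor formula at $c_1$ and use the identity $\frac d{dt}s\Phi(t/s)=t^{-2}(t-s)_+^2$. This gives
\begin{equation*}
\cD[\phi]=\frac12\int\limits_{c_1}^{c_2}s\,\cD[\Phi(\,\cdot\,/s)]\,(s^2\phi'(s))'''\,ds.
\end{equation*}
By Lemma~\ref{lmMat}, $\cD[\Phi(\,\cdot\,/s)]\ge0$, which proves the sufficiency. Suppose now that $(t^2\phi')'''<0$ near a point $t_0$. We take non-commuting $2\times2$ matrices $F$ and $G$ close to $t_0I$ and $I$, respectively. They have no common eigenvector, so all $w_{ij}$ are positive and $\|K\|<c_2$. Then $\cD[\Phi(\,\cdot\,/s)]>0$ for $\|K\|<s<c_2$, and $\cD[\phi]<0$.
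\end{proof}

\subsection{Proof of Theorem~\ref{thTr}}\label{ssTr}

Let bounded self-adjoint operators $K_m$ converge strongly to $K$, and let $\phi\ge0$ be continuous. Then $\phi(K_m)\to\phi(K)$ strongly, and by the Fatou lemma
\begin{equation}\label{fatou}
\Tr\phi(K)\le\liminf_{m\to\infty}\Tr\phi(K_m).
\end{equation}
The functions $f$ and $g$ are uniform limits of smaller non-negative functions taking finitely many values. By (\ref{fatou}) and the monotonicity of $\Phi$, it suffices to consider
\begin{equation*}
f=\sum_is_i\one_{X_i},\qquad g=\sum_jt_j\one_{Y_j},
\end{equation*}
where the sums are finite, and in each of them the values are positive and distinct and the sets are disjoint and of positive measure.

We choose orthonormal bases in the ranges of the projections $\one_{X_i}$ and $\one_{Y_j}(D)$. Let $P_i^m$ and $Q_j^m$ be the projections onto the spans of the first $m$ vectors of these bases. Then
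\begin{equation*}
\Tr P_i^mQ_j^m\le\|\one_{X_i}\one_{Y_j}(D)\|_2^2=(2\pi)^{-d}|X_i|\,|Y_j|.
\end{equation*}
The operators $F_m:=\sum s_iP_i^m$ and $G_m:=\sum t_jQ_j^m$ act in a common finite-dimensional subspace and vanish on its orthogonal complement. We apply Lemma~\ref{lmMat} in this subspace. The zero eigenvalues contribute nothing to the right-hand side of (\ref{mat}), so
\begin{equation*}
\Tr\Phi\big(F_m^{\frac12}G_mF_m^{\frac12}\big)\le\frac1{(2\pi)^d}\sum_{i,j}\Phi(s_it_j)|X_i|\,|Y_j|.
\end{equation*}
Since $F_m^{1/2}\to f^{1/2}$ and $G_m\to g(D)$ strongly, (\ref{fatou}) yields (\ref{trace}).

For the sharpness we need a standard lemma of Szeg\H{o} type, which we prove for completeness.

\begin{lemma}\label{lmSz}
Let $p\ge0$ and $g$ be real, bounded, measurable and compactly supported, and let $K_h:=p^{1/2}g(hD)p^{1/2}$. Then for each $s>0$
\begin{equation*}
\liminf_{h\to+0}h^dn(s;K_h)\ge(2\pi)^{-d}\big|\{(x,\xi):\,p(x)g(\xi)>s\}\big|.
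\end{equation*}
\end{lemma}

\begin{proof}
Let $F$ be the multiplication by $p$ and $G:=g(hD)$. The operators $FG$ and $K_h$ are of trace class \cite[Ch.~4]{Si}, and $\|FG\|_2=O(h^{-d/2})$. The kernel of $G$ is $h^{-d}k((x-y)/h)$ with $k\in L_2(\R^d)$, so by dominated convergence
\begin{equation*}
h^d\|[F,G]\|_2^2=\int\limits_{\R^d}|k(z)|^2\,\|p(\,\cdot+hz)-p\|_{L_2(\R^d)}^2\,dz\to0.
\end{equation*}
For $m\ge2$, the difference $\Tr(FG)^m-\Tr F^mG^m$ is a finite sum of terms $\pm\Tr([F,G]X)$, where $X$ is a word in $F$ and $G$ containing both letters. For such a word $\|X\|_2=O(h^{-d/2})$. Hence
\begin{equation*}
\lim_{h\to+0}h^d\Tr K_h^m=\lim_{h\to+0}h^d\Tr F^mG^m=(2\pi)^{-d}\iint\big(p(x)g(\xi)\big)^m\,dx\,d\xi.
\end{equation*}
By the Weierstrass theorem, $h^d\Tr\phi(K_h)\to(2\pi)^{-d}\iint\phi(pg)\,dx\,d\xi$ for each continuous $\phi$ vanishing near zero. It remains to let $\phi$ increase to $\one_{(s,\infty)}$.
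\end{proof}

We have $\Tr\Phi(K)=\int_1^\infty n(s;K)\Phi'(s)\,ds$. Let $f$ and $g$ be compactly supported, with $\iint\Phi(fg)\,dx\,d\xi>0$. By Lemma~\ref{lmSz} and the Fatou lemma, the ratio of the two sides of (\ref{trace}) for the pair $f$, $g(h\,\cdot)$ tends to $1$ as $h\to+0$. This completes the proof of Theorem~\ref{thTr}.

\section{Upper bounds for the number of eigenvalues}

In this section we prove Theorems~\ref{thN}, \ref{thOpt} and~\ref{thCLR}. Since $\Phi(\vk)\,n(1;K)\le\Tr\Phi(\vk K)$, Theorem~\ref{thTr} gives, for bounded $f,g\ge0$ and $\vk>1$,
\begin{equation}\label{count}
n\big(1;f^{\frac12}g(D)f^{\frac12}\big)\le\frac1{(2\pi)^d\,\Phi(\vk)}\iint\Phi\big(\vk f(x)g(\xi)\big)\,dx\,d\xi.
\end{equation}
We shall also use the following computation. If $q>1$ and $|\{g>s\}|\le Ms^{-q}$ for all $s>0$, then
\begin{equation}\label{weak}
\iint\Phi(\vk fg)\,dx\,d\xi\le M\vk^q\int\limits_1^\infty\Big(1-\frac1s\Big)^2\frac{ds}{s^q}\int\limits_{\R^d}f^q\,dx
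=\Phi(\vk)\,C_q(\vk)\,M\int\limits_{\R^d}f^q\,dx.
\end{equation}
Equality holds here if $|\{g>s\}|=Ms^{-q}$ for all $s>0$.

\subsection{Proof of Theorem~\ref{thN}}

We start with the Birman--Schwinger reduction of \cite[Sect.~7]{BPZ1}, written in terms of quadratic forms.

\begin{lemma}\label{lmBS}
For $\l<\mu_0$ we have $N(\l)\le n\big(1;f_\l^{1/2}g_\l(D)f_\l^{1/2}\big)$. Equality holds if $V\le0$ and $\hat a\le0$.
\end{lemma}

\begin{proof}
The operators $S:=V_-/|\l|$ and $T:=\hat a_-(D)/|\l|$ are non-negative, and their norms are less than $1$. We have $\l-\cL\le|\l|(S+T-1)$, with equality if $V\le0$ and $\hat a\le0$. Let $Y:=S^{1/2}(1-T)^{-1/2}$. Then
\begin{equation*}
S+T-1=(1-T)^{\frac12}(Y^*Y-1)(1-T)^{\frac12}.
\end{equation*}
Since $(1-T)^{-1}=1+g_\l(D)$ and $S=(1-S)f_\l$, we also have
\begin{equation*}
YY^*-1=S^{\frac12}g_\l(D)S^{\frac12}-(1-S)=(1-S)^{\frac12}\big(f_\l^{\frac12}g_\l(D)f_\l^{\frac12}-1\big)(1-S)^{\frac12}.
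\end{equation*}
By the minimax principle, $n(0;\,\cdot\,)$ is monotone and is preserved under the map $K\mapsto X^*KX$ with invertible $X$. Together with $n(1;Y^*Y)=n(1;YY^*)$, this proves the lemma.
\end{proof}

For $\l<\mu_0$ the functions $f_\l$ and $g_\l$ are bounded, so (\ref{main}) follows from Lemma~\ref{lmBS} and (\ref{count}). As $\l$ increases to $\mu_0$, the number $N(\l)$ increases to $N(\mu_0)$, and $f_\l g_\l\le f_{\mu_0}g_{\mu_0}$. This gives (\ref{main}) for $\l=\mu_0$.

\subsection{Proof of Theorem~\ref{thOpt}}

We fix a normalized function $u$ supported in the unit ball and such that $\tilde u>0$ everywhere. For instance, one can take the product of a Gaussian and $\psi*\psi$, where $\psi\ne0$ is real, even and has small support. We choose $L$ so that
\begin{equation*}
(1+\e)\int\limits_{|\xi|<L}|\tilde u|^2\,d\xi>1,\qquad\text{and let}\quad c_0:=\min_{|\xi|\le L}|\tilde u(\xi)|^2>0.
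\end{equation*}
Let $\l'<\l$, $t':=v/(|\l'|-v)$, and let $m$ be the integral of $t'g_{\l'}$ over the set $\{t'g_{\l'}>1+\e\}$. Suppose that $m>0$. Then this set is a ball centred at the origin, of some radius $R$. We define $r$ by $c_0mr^d=2$ and put $u_r(x):=r^{-d/2}u(x/r)$. We claim that
\begin{equation}\label{test}
t'\int\limits_{\R^d}g_{\l'}(\xi)\,r^d|\tilde u(r\xi)|^2\,d\xi>1.
\end{equation}
If $rR\ge L$, this follows by integrating over $|\xi|<L/r$, in view of the choice of $L$. If $rR<L$, the part of the left-hand side coming from $|\xi|<R$ is at least $c_0mr^d=2$.

Now let $V\in C_0^\infty(\R^d)$ satisfy $-v\le V\le0$, $V=-v$ for $|x|\le r$ and $V=0$ for $|x|\ge2r$. Then $f_{\l'}=t'$ on the support of $u_r$. By (\ref{test}) and the equality case of Lemma~\ref{lmBS},
\begin{equation*}
1\le N(\l')\le N(\l)\le\omega_d(2r)^d\,\cG(v).
\end{equation*}
Hence $\cG(v)\ge c_0m/(2^{d+1}\omega_d)$, which is trivially true also for $m=0$. Letting $\l'$ increase to $\l$, we get (\ref{opt}) by monotone convergence.

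\subsection{Proof of Theorem~\ref{thCLR}}

Consider a finite-dimensional subspace as in the definition of $N(T,U)$. Its unit sphere is compact, so the strict inequality in that definition persists when $T$ and $U$ are replaced by $T+\e$ and $f:=\min\{U,\e^{-1}\}$ with a small $\e>0$. Let $g:=(T+\e)^{-1}$. On the image of the subspace under $(T(D)+\e)^{1/2}$ we have $\|f^{1/2}g^{1/2}(D)v\|>\|v\|$ for $v\ne0$. Therefore the dimension of the subspace is at most $n(1;f^{1/2}g(D)f^{1/2})$. Since $fg\le U/T$, estimate (\ref{genT}) follows from (\ref{count}).

For $T=|\xi|^{2s}$ we have $|\{T^{-1}>t\}|=\omega_dt^{-q}$, and (\ref{weak}) gives the first part of (\ref{clr}). Finally, $\Phi(e^z)=2(\sinh z-z)\ge z^3/3$ for $z>0$. The choice $\vk=e^{3/q}$ gives the stated bound for $C_q$.

\section{Moments of eigenvalues}

In this section we prove Theorem~\ref{thM}. We again begin with matrices.

\begin{lemma}\label{lmAdd}
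Let $A_1=\sum_is_iP_i$ and $A_2=\sum_jt_jQ_j$ be the spectral decompositions of two Hermitian matrices, and let $w_{ij}:=\Tr P_iQ_j$. Then for $\g\ge2$
\begin{equation*}
\Tr(A_1+A_2)_+^\g\le R_\g\sum_{i,j}w_{ij}(s_i+t_j)_+^\g.
\end{equation*}
\end{lemma}

\begin{proof}
For $\g=3$ this is \cite[Lemma~4]{KM}. It also follows from Lemma~\ref{lmMat} with $F=e^{\e A_1}$, $G=e^{\e A_2}$ as $\e\to+0$, because $\Phi(1+z)=z_+^3/3+O(z^4)$.

Let $\g=2$ and $Y:=\sum(s_i+t_j)_+P_iQ_j$. Since $|t|=\frac2\pi\int_0^\infty(1-\cos rt)r^{-2}\,dr$, we have
\begin{equation*}
2Y-(A_1+A_2)=\sum_{i,j}|s_i+t_j|P_iQ_j=\frac1\pi\int\limits_0^\infty\big(2-e^{\iu rA_1}e^{\iu rA_2}-e^{-\iu rA_1}e^{-\iu rA_2}\big)\frac{dr}{r^2}.
\end{equation*}
The products of the exponentials are unitary, so the integrand has a non-negative real part. Hence $A_1+A_2\le Y+Y^*$, and by the minimax principle $\Tr(A_1+A_2)_+^2\le4\|Y\|_2^2$. The matrices $P_iQ_j$ are mutually orthogonal in the Hilbert--Schmidt product, and $\|P_iQ_j\|_2^2=w_{ij}$. This proves the case $\g=2$.

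The other values of $\g$ follow by the argument of Aizenman and Lieb \cite{AL}. For $\g>\g_0$, the function $t_+^\g$ is a positive multiple of $\int_0^\infty(t-r)_+^{\g_0}r^{\g-\g_0-1}\,dr$, and we apply the case $\g_0=2$ or $\g_0=3$ to $A_1-r$ and $A_2$.
\end{proof}

Let $M:=\max\{\sup|V|,\sup|\hat a|\}$, $f:=M-V$, $g:=M-\hat a$, $E:=2M-\l$ and $\phi(t):=(t-E)_+^\g$. Then $0\le f,g\le E$, and the left-hand side of (\ref{moments}) equals $\Tr\phi(f+g(D))$. We approximate $f$ and $g$ as in Section~\ref{ssTr} and apply Lemma~\ref{lmAdd} to $F_m-E$ and $G_m$. The zero eigenvalues of $F_m$ and $G_m$ again contribute nothing, since $\phi=0$ on $[0,E]$. By (\ref{fatou}) we obtain
\begin{equation*}
\Tr\phi\big(f+g(D)\big)\le\frac{R_\g}{(2\pi)^d}\iint\phi\big(f(x)+g(\xi)\big)\,dx\,d\xi,
\end{equation*}
which is (\ref{moments}).

We turn to the last statement of the theorem. Let $\chi_0$ be the indicator of the unit ball, and let $\chi\in C_0^\infty(\R^d)$ satisfy $\chi_0\le\chi\le1$ and vanish for $|x|\ge1+\e$. We take $V(x)=-\chi(x)$, $\hat a(\xi)=-\chi(h\xi)$ and $\l=\mu_0=-1$. Let $P$ be the multiplication by $\chi_0$, let $Q:=\chi_0(hD)$, and let $\sigma_1\ge\sigma_2\ge\ldots$ be the non-zero singular values of $PQ$. Then
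\begin{equation*}
\sigma:=\sum_k\sigma_k^2=(2\pi h)^{-d}\omega_d^2,
\end{equation*}
and the right-hand side of (\ref{moments}) is at most $R_\g(1+\e)^{2d}\sigma$. The eigenvalues of $P+Q$ above $1$ are the numbers $1+\sigma_k$. Since $\cL\le-P-Q$, the left-hand side of (\ref{moments}) is at least $\sum\sigma_k^\g$.

If $\g<2$, then $\sigma^{-1}\sum\sigma_k^\g\ge\sigma_1^{\g-2}\ge\sigma^{\g/2-1}$, and this tends to infinity as $h\to\infty$. So no finite $R_\g$ exists. As $h\to+0$, Lemma~\ref{lmSz} shows that for each $s<1$ at least $(1-o(1))\sigma$ of the numbers $\sigma_k^2$ exceed $s$. Hence $R_\g(1+\e)^{2d}\ge1$ for each $\e>0$. The proof of Theorem~\ref{thM} is complete.

\section{Finite and infinite discrete spectrum}

In this section we prove Theorems~\ref{thF} and~\ref{thW}. In both of them $\mu_0=V_{\min}<a_{\min}$.

\subsection{Proof of Theorem~\ref{thF}}

We use (\ref{main}) with $\l=\mu_0$ and $\vk=2$. The function $g_{\mu_0}\le\hat a_-/(a_{\min}-\mu_0)$ is bounded and belongs to $L_q(\R^d)$. By its boundedness, there is $s_0>0$ such that the integral in (\ref{main}) does not change when $f_{\mu_0}$ is replaced by $f:=f_{\mu_0}\one_{\{f_{\mu_0}>s_0\}}$. For $s\ge s_0$ the set
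\begin{equation*}
\{f>s\}=\Big\{V<V_{\min}+\frac{|\mu_0|}{1+s}\Big\}
\end{equation*}
is bounded, and its measure is $O(s^{-q})$ as $s\to\infty$. Hence $|\{f>s\}|\le Ms^{-q}$ for some $M$ and all $s>0$. By (\ref{weak}) with the two functions interchanged, the integral in (\ref{main}) is finite.

\subsection{Proof of Theorem~\ref{thW}}

Let $\l=\mu_0-\tau$, $\rho:=\tau^{1/\a}$ and $h:=\tau^{1/\b-1/\a}$, so that $h\to0$ as $\tau\to+0$. We introduce the variables $y$, $\eta$ by $x=x_0+\rho y$, $\xi=\tau^{-1/\b}\eta$, and the functions
\begin{equation*}
p_\tau(y):=\frac{\tau}{\tau+V(x)-V_{\min}},\qquad B_\tau(\eta):=-\frac{\hat a(\xi)}\tau,\qquad p:=\frac1{1+W}.
\end{equation*}
Then $p_\tau\to p$ pointwise, and locally uniformly in Case~1. Also, $B_\tau\to B$ locally uniformly outside the origin, and $|B_\tau(\eta)|\le C|\eta|^{-\b}$. The operator $\tau^{-1}(\cL-\l)$ is unitarily equivalent to $p_\tau^{-1}-B_\tau(hD)$. Therefore
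\begin{equation*}
N(\l)=n(1;K_\tau),\qquad K_\tau:=p_\tau^{\frac12}B_\tau(hD)p_\tau^{\frac12}.
\end{equation*}
By homogeneity, $(2\pi)^{-d}|\{(y,\eta):\,p(y)B(\eta)>s\}|=Zs^{-q}$ for all $s>0$.

\medskip

\noindent{\it Lower bound.} We claim that
\begin{equation}\label{low}
\liminf_{\tau\to+0}h^dn(s;K_\tau)\ge Zs^{-q},\qquad s>0.
\end{equation}
Fix $R>1$ and let $p^R:=(1-R^{-1})p\one_{\{|y|<R\}}$. In both cases $p^R\le p_\tau$ for small $\tau$. Replacing $p_\tau$ by $p^R$ multiplies $K_\tau$ on both sides by a self-adjoint contraction, and so does not increase $n(s;K_\tau)$.

Next, fix $\d>0$, choose $\e\in(0,1)$ with $C\e^\b\le\d$, and let $B^\e:=B\one_{\{\e\le|\eta|\le1/\e\}}$. For small $\tau$ we have $B^\e\le B_\tau+\d+|B_\tau|\one_{\{|\eta|<\e\}}$. Since $p^R\le1$, it follows that
\begin{equation*}
(p^R)^{\frac12}B^\e(hD)(p^R)^{\frac12}\le(p^R)^{\frac12}B_\tau(hD)(p^R)^{\frac12}+\d+\cR,
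\end{equation*}
where $\cR\ge0$ and $\Tr\cR\le C_Rh^{-d}\e^{d-\b}$, with $C_R$ independent of $\tau$ and $\e$. We have $n(\d;\cR)\le\d^{-1}\Tr\cR$. By the minimax principle and Lemma~\ref{lmSz},
\begin{equation*}
\liminf_{\tau\to+0}h^dn(s;K_\tau)\ge(2\pi)^{-d}\big|\{p^RB^\e>s+2\d\}\big|-C_R\d^{-1}\e^{d-\b}.
\end{equation*}
Letting in turn $\e\to0$, $\d\to0$ and $R\to\infty$, we obtain (\ref{low}).

\medskip

\noindent{\it Upper bound.} Choose $\vk>1$ with $\vk|a_{\min}|<|V_{\min}|$. The function $\Phi(\vk p_\tau(B_\tau)_+)$ vanishes unless $V(x)<V_{\min}+\vk|a_{\min}|$. As the latter number is negative, this confines $x$ to a fixed bounded set. On any bounded set of $x$ we have $p_\tau\le p^*$, where $p^*(y)=(1+c|y|^\a)^{-1}$ with some $c>0$ in Case~1, and $p^*$ is the indicator of that set in Case~2. Since $\a q>d$ in Case~1, in both cases $p^*\in L_q(\R^d)$. By (\ref{weak}), the function $\Phi(\vk Cp^*(y)|\eta|^{-\b})$ is an integrable majorant.

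Replacing $B_\tau$ by $(B_\tau)_+$ does not decrease $n(s;K_\tau)$. So Theorem~\ref{thTr} and dominated convergence give
\begin{equation}\label{up}
\begin{aligned}
\limsup_{\tau\to+0}\int\limits_{1/\vk}^\infty h^dn(s;K_\tau)\,\vk\Phi'(\vk s)\,ds&\le\frac1{(2\pi)^d}\iint\Phi(\vk pB_+)\,dy\,d\eta\\
&=\int\limits_{1/\vk}^\infty Zs^{-q}\,\vk\Phi'(\vk s)\,ds<\infty.
\end{aligned}
\end{equation}
Suppose that $h^dn(1;K_\tau)\ge Z+2\d$ with some $\d>0$ along a sequence $\tau\to0$. Since $n(s;K_\tau)$ is non-increasing in $s$, along this sequence $h^dn(s;K_\tau)\ge Zs^{-q}+\d$ for all $s$ in some interval $(s_0,1)\subset(1/\vk,1)$. Together with (\ref{low}) and the Fatou lemma, this contradicts (\ref{up}). Hence $h^dN(\l)\to Z$, which is (\ref{weyl}).

\medskip

It remains to find the limit of the right-hand side of (\ref{main}), now for an arbitrary $\vk>1$. We have $dx\,d\xi=h^{-d}\,dy\,d\eta$ and
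\begin{equation*}
f_\l(x)g_\l(\xi)=p_\tau(y)\,(B_\tau)_+(\eta)\,\frac{V_-(x)}{|\l|-\hat a_-(\xi)}.
\end{equation*}
The last factor is uniformly bounded, and it tends to $1$ whenever $p(y)>0$ and $\eta\ne0$. The function $g_\l$ is uniformly bounded and $f_\l\le f_{\mu_0}$ vanishes at infinity, so the integrand in (\ref{main}) is again supported in a fixed bounded set of $x$. A majorant of the same form as above therefore applies. By the equality case of (\ref{weak}), the limit is
\begin{equation*}
\frac1{(2\pi)^d\,\Phi(\vk)}\iint\Phi(\vk pB_+)\,dy\,d\eta=C_q(\vk)Z.
\end{equation*}
This completes the proof of Theorem~\ref{thW}.

\end{document}
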